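\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
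\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\ann}{ann}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Isomorphism of metabelian groups]
{Isomorphism is decidable for one-dimensional metabelian groups and for abelian-by-cyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the isomorphism problem for finitely generated metabelian groups whose derived subgroup has Krull dimension at most one, and for all finitely generated abelian-by-cyclic groups.
The first class contains every finitely generated metabelian group of finite Pr\"ufer rank.
Neither finite presentability nor any condition on torsion is assumed.
The proof rests on an isomorphism test, with congruence conditions, for one-dimensional modules over finitely generated commutative rings of any characteristic.
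We also decide isomorphism of arbitrary finitely generated modules over $\Z[t]$, $\Z[t^{\pm1}]$ and $\F_q[x,y]$.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Since the work of Hall \cite{Hal54}, finitely generated metabelian groups have been studied through commutative algebra: the derived subgroup of such a group is a noetherian module over the group ring of its abelianization.
This makes many of their algorithmic problems tractable.
The word problem is decidable, as are the subgroup membership problem \cite{Rom74} and the conjugacy problem \cite{Nos82}.
Baumslag, Cannonito and Robinson \cite{BCR94} developed a general algorithmic theory.
The isomorphism problem is not covered by that theory, and Baumslag, Mikhailov and Orr single it out in \cite{BMO12} as the main question about these groups.

Positive answers are known under strong finiteness conditions.
Grunewald and Segal solved the isomorphism problem for nilpotent groups \cite{GS80b}, and Segal solved it for polycyclic-by-finite groups \cite{Seg90}.
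Groves and Miller showed how to recognize free metabelian groups \cite{GM86}.
For modules, Grunewald \cite{Gru80} and Sarkisyan \cite{Sar79} decided conjugacy of integer matrices, and orbit problems for $S$-arithmetic groups in characteristic zero are treated in \cite{GS85}.
Kim and Roush \cite{KR88} decided shift equivalence.
Over $\Z$, this is isomorphism of the $\Z[t^{\pm1}]$-modules underlying ascending HNN extensions of $\Z^n$.

In this paper we treat two classes in which the derived subgroup may have infinite rank and infinite torsion.
For a finitely generated metabelian group $G$, let $\dim G$ be the Krull dimension of $[G,G]$ as a module over the group ring of $G/[G,G]$.

\begin{theorem}[Theorems~\ref{thm:dimone} and \ref{thm:abc}]\label{thm:A}
There is an algorithm which decides whether two finitely generated metabelian groups are isomorphic, provided that each of them satisfies one of the following conditions:
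\begin{enumerate}[label=\textup{(\alph*)}]
\item it has dimension at most one;
\item it is abelian-by-cyclic.
\end{enumerate}
In particular, isomorphism is decidable for finitely generated metabelian groups of finite Pr\"ufer rank.
\end{theorem}

The class (a) also arises in probability, as the class of metabelian groups with large return probability studied by Jacoboni \cite{Jac19}.
Besides the polycyclic metabelian groups, it contains the solvable Baumslag--Solitar groups, the lamplighter groups $(\Z/n)\wr\Z$, and all finitely generated groups of affine transformations of a line over a global field.

The group-theoretic result is deduced from a refined form of the following theorem on modules.

\begin{theorem}[Corollary~\ref{cor:modules} and Theorem~\ref{thm:surface}]\label{thm:B}
Isomorphism is decidable for each of the following classes:
\begin{enumerate}[label=\textup{(\alph*)}]
\item finitely generated modules of Krull dimension at most one over a finitely generated commutative ring, the ring being part of the input;
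\item all finitely generated modules over $\Z[t]$, $\Z[t^{\pm1}]$, $\F_q[x,y]$ or $\F_q[x^{\pm1},y^{\pm1}]$.
\end{enumerate}
\end{theorem}

Two established methods enter the proofs.
The first studies modules over an order through a conductor, reduced norms and strong approximation.
It goes back to Eichler and Jacobinski, see \cite{Rei75}, and is used algorithmically over number fields in \cite{BHJ22}.
We apply it to endomorphism rings which have nilpotent elements and components of several characteristics at once.

The second is the reduction of isomorphism problems to orbit problems for arithmetic groups, due to Grunewald and Segal.
Our groups are not determined by a lattice in a rational vector space, so we use this reduction only to approximate the answer.
The key point is Proposition~\ref{prop:index}: if $\dim G\leq1$, then the image of $\Aut G$ in the automorphism group of the torsion-free abelianization has finite index in an arithmetic group which can be written down.
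This leaves finitely many isomorphisms of the abelianizations to examine, and each is tested by the module algorithm.

We do not settle the isomorphism problem for all finitely generated metabelian groups.
The only groups of dimension greater than one treated here are the abelian-by-cyclic ones.

\medskip
\noindent
{\bf Notation and conventions.}
A metabelian group is given by a finite presentation in the variety of metabelian groups; every finitely generated one has such a presentation \cite{Hal54}.
Commutative rings and their modules are given by finite presentations, and module-finite algebras by a module presentation and a multiplication table.
The dimension of a $C$-module $M$ is the Krull dimension of $C/\ann M$.

A \emph{global field} is a finite extension of $\Q$ or of $\F_p(t)$.
For such a field $K$, the letter $S$ denotes a finite nonempty set of places containing all archimedean ones, and $O_S$ is the ring of $S$-integers.
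Lattices over $O_S$ have full rank.
We write $\Omega$ for the algebraic closure of $\Q$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{On metabelian groups and arithmetic}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Definitions and effective constructions}

\begin{definition}\label{def:dim}
For a finitely generated metabelian group $G$, we put
\[
Q=G/[G,G],\qquad M=[G,G],
\]
and denote by $e\in H^2(Q,M)$ the class of the extension $G$.
Conjugation makes $M$ a finitely generated $\Z Q$-module, and we define $\dim G=\dim M$.
The corresponding objects for a group $G_i$ carry the index $i$.
\end{definition}

\begin{example}\label{ex:rank}
If $\fp$ is a minimal prime of $M$, then $\Z Q/\fp$ embeds in $M$.
A finitely generated domain of dimension at least two contains $\Z[x]$ or $\F_p[x,y]$, and so its additive group has infinite Pr\"ufer rank.
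Hence $\dim G\leq1$ whenever $G$ has finite Pr\"ufer rank.
The group $(\Z/n)\wr\Z$, for $n\geq2$, has dimension one and infinite rank.
The abelian-by-cyclic group $\Z\wr\Z$ has dimension two.
\end{example}

We use the following standard algorithms freely.
\begin{enumerate}[label=\textup{(E\arabic*)},leftmargin=35pt]
\item\label{E1}
For finitely generated modules over a finitely generated commutative ring, one can test membership in submodules and compute kernels, preimages, annihilators, $\Hom$, $\Ext^i$, minimal primes and dimensions.
Such a module is finite exactly when it has no prime of positive dimension in its support, and its elements can then be listed.
One can eliminate variables and compute radicals.
In particular, a finite ring homomorphism $C\to O$ yields a computable presentation of the $C$-module $O$.
See \cite{Sei74,BCM81,GTZ88}.
\item\label{E2}
In a global field, one can compute valuations and a ring presentation of $O_S$, factor fractional ideals, and decide whether they are principal.
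One can compute generators and relations for the finitely generated group $O_S^\times$.
One can list the finitely many elements of a fractional ideal which satisfy given bounds at all places of $S$.
See \cite{Coh00,Hes02}.
\item\label{E3}
For a finitely generated metabelian group, one can compute a presentation of the $\Z Q$-module $M$ and express any element of $[G,G]$ in its generators \cite{BCR94}.
For a finitely generated nilpotent group, one can compute the Lie algebra of the rational Mal'cev completion, together with the logarithms of the generators \cite{GS80b,BCRS91}.
\end{enumerate}

\begin{lemma}\label{lem:H2}
Let $G$, $G_1$ and $G_2$ be finitely generated metabelian groups.
\begin{enumerate}
\item
The group $H^2(Q,M)$ is finitely generated, $Q$ acts trivially on it, and $H^2(Q,M\otimes\Q)=H^2(Q,M)\otimes\Q$.
The group, the class $e$ and the maps induced by module homomorphisms are computable.
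\item
An isomorphism $\alpha\colon Q_1\to Q_2$ is induced by an isomorphism $G_1\to G_2$ if and only if there is a $\Z Q_1$-isomorphism $\varphi\colon M_1\to\alpha^*M_2$ with $\varphi_*e_1=\alpha^*e_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The ring $\Z Q$ is commutative and noetherian, and $H^2(Q,M)=\Ext^2_{\Z Q}(\Z,M)$.
This gives the first sentence of (1).

Let $F$ be the free group on the $n$ given generators of $G$, and let $R$ be the kernel of $F\to Q$.
Fox derivatives identify $R/[R,R]$ with a computable submodule of $(\Z Q)^n$, and $H^2(Q,M)$ is the cokernel of
\[
\Hom_{\Z Q}((\Z Q)^n,M)\longrightarrow\Hom_{\Z Q}(R/[R,R],M).
\]
The class $e$ is represented by the map induced by $F\to G$, which is computable by \ref{E3}.
Assertion (2) is the classification of extensions with abelian kernel.
\end{proof}

\subsection{Arithmetic groups}

For a subset $X\subseteq\GL_d(\Omega)$, we write $X(\Z)=X\cap\GL_d(\Z)$.
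We need the following cases of the algorithms of Grunewald and Segal, and a theorem of Borel.

\begin{theorem}\label{thm:GS}
\cite[Algorithms~A and B]{GS80a}
\begin{enumerate}
\item
Given a rational representation of $\GL_d$ defined over $\Q$ and two rational vectors, one can decide whether they lie in the same $\GL_d(\Z)$-orbit.
\item
Given equations over $\Q$ for an algebraic subgroup $H\subseteq\GL_d$, one can compute a finite generating set of $H(\Z)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:Borel}
\cite[Theorem~4.1]{PR94}
A surjective homomorphism of linear algebraic groups, defined over $\Q$, maps arithmetic subgroups onto arithmetic subgroups.
\end{theorem}

\begin{lemma}\label{lem:coset}
Let $H\subseteq\GL_d(\Omega)$ be a closed subgroup and $X$ a left coset of $H$.
Suppose that both are defined over $\Q$, and that their vanishing ideals in $\Q[y_{ij}]$ are given.
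Then one can decide whether $X(\Z)$ is empty, and find an element if it is not.
\end{lemma}
\begin{proof}
Choose $D$ such that both ideals are generated in degrees at most $D$.
Let $W_H$ and $W_X$ be their intersections with $\Q[y_{ij}]_{\leq D}$.
The group $\GL_d$ acts on this space by $(gf)(y)=f(g^{-1}y)$.
For $g\in\GL_d(\Z)$, we have
\[
g\in X\quad\Longleftrightarrow\quad gH=X\quad\Longleftrightarrow\quad gW_H=W_X.
\]
We may therefore assume that $W_H$ and $W_X$ have the same dimension $r$.
Let $w_H$ and $w_X$ be primitive vectors of $\bigwedge^r\Z[y_{ij}]_{\leq D}$ spanning their top exterior powers.
Since $\GL_d(\Z)$ preserves this lattice, the last condition says that $gw_H=\pm w_X$.
Theorem~\ref{thm:GS}(1) decides whether such a $g$ exists.
If so, it is found by enumeration.
\end{proof}

\subsection{Reduced norms on cosets of lattices}

Let $B$ be a central simple algebra of degree $n$ over a global field $K$.
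We write $\nrd$ and $\trd$ for its reduced norm and trace, and $\SL_1(B)$ for the algebraic group of elements of reduced norm one.

\begin{theorem}\label{thm:classical}
The following statements hold.
\begin{enumerate}
\item
\textup{(Hasse--Schilling; \cite[Chapter~XI, \S3]{Wei74}, \cite[\S33]{Rei75})}
An element $\nu\in K^\times$ is a reduced norm from $B$ if and only if it is positive at every real place where $B$ does not split.
\item
\textup{(Strong approximation; \cite[Theorem~7.12]{PR94}, \cite{Pra77})}
If $n\geq2$ and $B_v$ is not a division algebra for some $v\in S$, then $\SL_1(B)(K)$ is dense in the restricted product of the groups $\SL_1(B)(K_v)$ over $v\notin S$.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop:norm}
Given an $O_S$-lattice $P\subseteq B$ and elements $b_0\in B$ and $\nu\in K^\times$, one can decide whether there exists $b\in b_0+P$ with $\nrd(b)=\nu$.
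\end{proposition}
\begin{proof}
For $n=1$ this is a membership test, so let $n\geq2$.
We run three searches in parallel.

(i)
Enumerate $b_0+P$, and answer yes if a solution appears.

(ii)
Answer no if a local obstruction appears.
One kind of obstruction is a real place at which $\nu$ is negative and $B$ does not split.
This can be tested, since $B$ splits at a real place exactly when the quadratic form $\trd(b^2)$ has positive signature there.
The other kind is a nonzero $a\in O_S$ such that
\begin{equation}\label{eq:congruence}
\nrd(b)-\nu\in aO_S
\end{equation}
has no solution in $b_0+P$.
By clearing denominators, we find a nonzero $c\in O_S$ with
\[
\nrd(b+acx)-\nrd(b)\in aO_S
\qquad(b\in b_0+P,\ x\in P,\ a\in O_S).
\]
As $P/acP$ is finite, solvability of \eqref{eq:congruence} is a finite check for each $a$.

(iii)
Fix a $K$-basis of $B$, and let $\|\cdot\|_v$ be the associated maximum norm on $B_v$.
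Search for a rational number $\delta>0$ such that
\begin{equation}\label{eq:anisotropic}
|\nrd(b)|_v\geq\delta\|b\|_v^n\qquad(v\in S,\ b\in B_v).
\end{equation}
At an archimedean place, this inequality is a decidable statement about real algebraic numbers.
At a nonarchimedean place, scale the norm form to have integral coefficients.
A lower bound is then certified by a power of the maximal ideal modulo which the form has no primitive zero.
If \eqref{eq:anisotropic} is obtained, the coordinates of every solution lie in a known fractional ideal and satisfy known bounds on $S$.
We list the candidates by \ref{E2} and give the answer.

Any answer produced in this way is correct.
It remains to show that one search terminates.
If $B_v$ is a division algebra for every $v\in S$, then $\nrd$ has no zero on the compact unit spheres, and (iii) terminates.

Suppose that some $B_v$ with $v\in S$ is not a division algebra, and that (ii) does not terminate.
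By Theorem~\ref{thm:classical}(1), there is $x\in B$ with $\nrd(x)=\nu$.
For $v\notin S$, put
\[
U_v=\{y\in\SL_1(B)(K_v)\mid xy\in b_0+P_v\}.
\]
This set is open.
It is nonempty because all congruences \eqref{eq:congruence} are solvable and $b_0+P_v$ is compact.
Fix an $O_S$-order $\Delta\subseteq B$.
For almost all $v$, we have $b_0+P_v=\Delta_v$ and $x\in\Delta_v^\times$, so that $U_v$ is the group of norm one elements of $\Delta_v$.
Hence $\prod_{v\notin S}U_v$ is a nonempty open subset of the restricted product.
By Theorem~\ref{thm:classical}(2), it contains a rational point $y$.
Then $xy\in b_0+P$ has norm $\nu$, and (i) terminates.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Deciding isomorphism}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{An auxiliary decision problem}

We shall need isomorphisms of modules which respect additional data.
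It is convenient to formulate the problem for idempotents in an algebra.

\begin{definition}
Let $\eps_1,\eps_2$ be idempotents of a ring $E$.
An element $\varphi\in\eps_2E\eps_1$ is \emph{$E$-invertible} if there is $\psi\in\eps_1E\eps_2$ with $\psi\varphi=\eps_1$ and $\varphi\psi=\eps_2$.
Equivalently, left multiplication by $\varphi$ is a bijection $\eps_1E\to\eps_2E$.
\end{definition}

We first consider orders in simple algebras.

\begin{lemma}\label{lem:order}
Let $\Delta$ be an $O_S$-order in a central simple algebra $D$ over a global field $K$.
Given idempotents $\eps_1,\eps_2\in\Delta$, a nonzero ideal $\fc\subseteq O_S$ and $\varphi_0\in\eps_2\Delta\eps_1$, one can decide whether $\varphi_0+\fc\,\eps_2\Delta\eps_1$ contains a $\Delta$-invertible element.
\end{lemma}
\begin{proof}
We may assume that $\eps_1D$ and $\eps_2D$ have the same nonzero dimension, since the answer is otherwise immediate.
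They are then isomorphic, and we find a $D$-invertible element $\theta\in\eps_2D\eps_1$ by enumeration.
Put $B=\eps_1D\eps_1$, and let $m$ and $n$ be the degrees of $D$ and $B$.
The given coset has the form $\theta(b_0+P)$ for an $O_S$-lattice $P\subseteq B$.

Left multiplication by $b\in B$ on $\eps_1D$ has determinant $\nrd(b)^m$.
Write $[\,\cdot:\cdot\,]$ for the index of two lattices, regarded as a fractional ideal of $O_S$.
For $b\in B^\times$, we have
\[
[\eps_2\Delta:\theta b\eps_1\Delta]=[\eps_2\Delta:\theta\eps_1\Delta]\cdot\nrd(b)^m.
\]
If $b\in b_0+P$, then $\theta b\eps_1\Delta\subseteq\eps_2\Delta$.
Thus $\theta b$ is $\Delta$-invertible if and only if $\nrd(b)^m$ generates $\fd=[\eps_2\Delta:\theta\eps_1\Delta]^{-1}$.
If $\fd$ is not the $m$th power of a principal ideal, the answer is no.
Otherwise we find $\nu_0$ with $\fd=\nu_0^mO_S$, and the condition becomes $\nrd(b)\in\nu_0O_S^\times$.

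Let $U$ be the group of units of $O_S$ congruent to $1$ modulo $\fc$.
Multiplication by $u\in U$ preserves the coset and multiplies reduced norms by $u^n$.
The group $O_S^\times/U^n$ is finite, and representatives $u_1,\dots,u_s$ are computable.
It suffices to apply Proposition~\ref{prop:norm} to $\nu_0u_1,\dots,\nu_0u_s$.
\end{proof}

For the rest of this subsection, $C$ is a finitely generated commutative ring of dimension at most one.
Every module-finite $C$-algebra differs from a product of such orders only by nilpotent and finite parts.

\begin{lemma}\label{lem:approx}
Given a module-finite $C$-algebra $E$, one can compute a homomorphism of module-finite $C$-algebras
\[
h\colon E\longrightarrow\Delta=\Delta_0\times\Delta_1\times\dots\times\Delta_r
\]
with nilpotent kernel and finite cokernel, such that:
\begin{enumerate}
\item $\Delta_0$ is finite;
\item for $i\geq1$, the ring $\Delta_i$ is an $O_{S_i}$-order in a central simple algebra over a global field $K_i$, and $C$ acts through a finite homomorphism $C\to O_{S_i}$.
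\end{enumerate}
\end{lemma}
\begin{proof}
We first prove existence.
The noetherian ring $E$ has finitely many minimal primes $J_i$, and their intersection is nilpotent.
The image $C_i$ of $C$ in $E_i=E/J_i$ is a domain.
If it has dimension zero, then it is a finite field and $E_i$ is finite.
Let $\Delta_0$ be the product of these finite rings.

If $C_i$ has dimension one, its fraction field is a global field.
Tensoring $E_i$ with this field gives a finite-dimensional prime algebra, which is therefore simple.
Let $K_i$ be its center.
The integral closure of $C_i$ in $K_i$ is finite over $C_i$.
Being a finitely generated Dedekind domain with fraction field $K_i$, it has the form $O_{S_i}$.
Put $\Delta_i=O_{S_i}E_i$.
Then $\Delta_i/E_i$ is a finitely generated torsion $C_i$-module, and hence is finite.
For the same reason, every nonzero two-sided ideal of $E_i$ has finite index.

The product $\prod_{j\neq i}J_j$ has nonzero image in $E_i$ and zero image in all other $E_j$.
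It follows that $E\to\prod_iE_i$ has finite cokernel.
This proves existence.

To find $h$, we enumerate all candidates.
A candidate consists of a finite $C$-algebra, pairs $(K_i,S_i)$, homomorphisms $C\to O_{S_i}$ with integral equations for the ring generators of $O_{S_i}$, orders given by generators in algebras given by structure constants, and images of the module generators of $E$.
Central simplicity is tested by linear algebra.
By \ref{E1}, we can check that the images define an algebra homomorphism with finite cokernel, and we can compute the powers of its kernel.
Running these checks in parallel, we eventually verify a candidate.
\end{proof}

\begin{theorem}\label{thm:algebra}
Let $E$ be a module-finite $C$-algebra with idempotents $\eps_1,\eps_2$.
Given $\varphi_0\in\eps_2E\eps_1$ and a $C$-submodule $P\subseteq\eps_2E\eps_1$ of finite index, one can decide whether $\varphi_0+P$ contains an $E$-invertible element.
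\end{theorem}
\begin{proof}
Take $h$ as in Lemma~\ref{lem:approx}.
Invertibility can be checked modulo a nilpotent ideal.
We may thus replace $E$ by $h(E)$, and assume that $E$ is a subalgebra of finite index in $\Delta$.

Let $\fc\subseteq C$ be the annihilator of the finite module
\[
(\Delta/E)\oplus(\eps_2\Delta\eps_1/P).
\]
Then $\fc\Delta$ is an ideal of finite index in $\Delta$, it is contained in $E$, and $\fc\,\eps_2\Delta\eps_1\subseteq P$.
Hence $\varphi_0+P$ is a computable finite union of cosets of $\fc\,\eps_2\Delta\eps_1$.
We examine them one at a time.

Each coset is a product of cosets in the factors $\Delta_i$.
We decide whether it contains a $\Delta$-invertible element by inspection in $\Delta_0$ and by Lemma~\ref{lem:order} in the other factors.
If it contains none, then it contains no $E$-invertible element.
Otherwise we find one, say $\varphi$, together with its inverse $\psi$.
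If $\varphi'$ is another $\Delta$-invertible element of the same coset, with inverse $\psi'$, then
\[
\psi-\psi'=\psi(\varphi'-\varphi)\psi'\in\fc\Delta\subseteq E.
\]
Therefore the coset contains an $E$-invertible element if and only if $\psi\in E$, which is a membership test.
\end{proof}

\begin{corollary}\label{cor:modules}
Let $N_1,N_2$ be finitely generated modules of dimension at most one over a finitely generated commutative ring $R$.
Given a coset of a submodule of finite index in $\Hom_R(N_1,N_2)$, one can decide whether it contains an isomorphism.
In particular, one can decide whether $N_1\cong N_2$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:algebra} to $C=R/\ann(N_1\oplus N_2)$, the algebra $E=\End_R(N_1\oplus N_2)$ and the two projections.
\end{proof}

The condition imposed by the extension classes of two groups need not have finite index.
We deal with it by passing to a subalgebra of the endomorphism ring.

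\begin{corollary}\label{cor:lift}
Let $G_1,G_2$ be finitely generated metabelian groups of dimension at most one.
One can decide whether a given isomorphism $\alpha\colon Q_1\to Q_2$ is induced by an isomorphism $G_1\to G_2$.
\end{corollary}
\begin{proof}
Identify $Q_1$ and $Q_2$ with one group $Q$ by means of $\alpha$.
By Lemma~\ref{lem:H2}, we must decide whether there is an isomorphism $\varphi\colon M_1\to M_2$ with $\varphi_*e_1=e_2$.
We may assume that $e_1$ and $e_2$ have the same order.

Let $E$ consist of the $\Z Q$-endomorphisms of $M_1\oplus M_2$ which map the subgroup
\[
\Z e_1\oplus\Z e_2\subseteq H^2(Q,M_1\oplus M_2)
\]
into itself.
Since $Q$ acts trivially on cohomology, $E$ is a computable module-finite algebra over $C=\Z Q/\ann(M_1\oplus M_2)$.
It contains the projections $\eps_1$ and $\eps_2$.
The required isomorphisms are exactly the $E$-invertible elements $\varphi\in\eps_2E\eps_1$ with $\varphi_*e_1=e_2$.

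If $e_2$ has finite order, the equation $\varphi_*e_1=e_2$ defines the empty set or a coset of a submodule of finite index in $\eps_2E\eps_1$.
Theorem~\ref{thm:algebra} applies.
If $e_2$ has infinite order, every $E$-invertible $\varphi$ satisfies $\varphi_*e_1=\pm e_2$, so one of $\pm\varphi$ is as required.
In this case we apply Theorem~\ref{thm:algebra} with $P=\eps_2E\eps_1$.
\end{proof}

\subsection{Proof of the theorem in dimension one}

\begin{theorem}\label{thm:dimone}
The isomorphism problem is decidable for finitely generated metabelian groups of dimension at most one.
\end{theorem}

All metabelian groups in this subsection are of this kind.
We may restrict attention to groups whose abelianizations have the same torsion-free rank $d$.
For each group, we fix a decomposition $Q=Q_{\mathrm{tors}}\times\Z^d$, so that $Q\otimes\Q=\Q^d$.
Let
\[
\Sigma(G_1,G_2)\subseteq\GL_d(\Z)
\]
be the set of maps between the torsion-free abelianizations induced by isomorphisms $G_1\to G_2$.
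A given matrix is induced by only finitely many isomorphisms $Q_1\to Q_2$.
Thus membership in $\Sigma(G_1,G_2)$ is decidable by Corollary~\ref{cor:lift}.
Our task is to decide whether this set is empty.

We attach three computable invariants to a group $G$.

\smallskip
\noindent\emph{The eigenvalues.}
Let $\CK$ be the product of the fraction fields of the rings $\Z Q/\fp$, where $\fp$ runs over the minimal primes of $M$ with $\Z Q/\fp$ infinite.
This is a finite, possibly empty, product of global fields.
Let $A$ be the image of $Q$ in $\CK^\times$, and let $\pi\colon\Q^d\to A\otimes\Q$ be the induced map.
The relations of $A$, and hence $\pi$, are computable by \ref{E2}.

\smallskip
\noindent\emph{The rational module.}
The vector space $V=M\otimes\Q$ has finite dimension.
The image of $\Q Q$ in $\End_\Q V$ is a commutative algebra, whose reduced quotient is the product of the factors of $\CK$ of characteristic zero.
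This quotient lifts uniquely to a subalgebra, through which we let $\CK$ act on $V$.
By Jordan decomposition, an element $q\in Q$ acts as
\begin{equation}\label{eq:jordan}
\bar q\cdot\exp\mu(q),
\end{equation}
where $\bar q$ is its image in $A$ and $\mu\colon\Q^d\to\End_\Q V$ is linear with nilpotent values.

Let $I$ be the augmentation ideal of $\Z Q$.
We have a decomposition of $\CK$-modules and $Q$-modules
\[
V=V^u\oplus V^\sharp,
\]
where $I$ is nilpotent on $V^u$ and $IV^\sharp=V^\sharp$.
Its projections are given by idempotents of $\CK$.

\smallskip
\noindent\emph{The Lie algebra.}
Put $c=\dim_\Q V$.
Let $L$ be the Lie algebra of the rational Mal'cev completion of the nilpotent group $G/I^cM$.
Since $(M/I^cM)\otimes\Q=V^u$, there is an exact sequence
\begin{equation}\label{eq:malcev}
1\longrightarrow V^u\longrightarrow\exp L\longrightarrow\Q^d\longrightarrow1
\end{equation}
with $V^u=[L,L]$.
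The homomorphism $G\to\exp L$ induces the natural maps $M\to V^u$ and $Q\to\Q^d$.

\begin{lemma}\label{lem:sigma}
The set $\CS(G_1,G_2)$ of ring isomorphisms $\sigma\colon\CK_1\to\CK_2$ with $\sigma(A_1)=A_2$ is finite and computable.
\end{lemma}
\begin{proof}
An isomorphism matches the factors of $\CK_1$ with those of $\CK_2$.
The isomorphisms between two number fields form a computable finite set.

Suppose that $\sigma$ matches function fields $K_1$ and $K_2$.
The field $K_i$ is generated by the image of $A_i$.
Let $S_i$ be the finite set of places of $K_i$ at which some element of this image has nonzero valuation.
Then $\sigma$ induces a bijection $S_1\to S_2$.
Let $a_1,\dots,a_s\in K_1$ be the images of generators of $A_1$.
The bijection determines the divisor of each $\sigma(a_j)$.
Since the constant field is finite, this leaves a computable finite list of candidates for the tuple $(\sigma(a_j))_j$.
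A candidate defines an embedding $K_1\to K_2$ exactly when it satisfies the same polynomial relations as $(a_j)_j$, which is decided by elimination.

Finally, the condition $\sigma(A_1)=A_2$ is tested in groups of $S$-units.
It implies that all the embeddings are surjective.
\end{proof}

\begin{definition}\label{def:comparison}
A \emph{comparison} from $G_1$ to $G_2$ is a quadruple $(\sigma,g,\beta,\lambda)$, where $\sigma\in\CS(G_1,G_2)$, $g\in\GL_d(\Omega)$, the map $\beta\colon V_1\otimes\Omega\to V_2\otimes\Omega$ is a linear isomorphism, and $\lambda\colon L_1\otimes\Omega\to L_2\otimes\Omega$ is an isomorphism of Lie algebras.
After extension of scalars to $\Omega$, we require:
\begin{enumerate}[label=\textup{(C\arabic*)},leftmargin=35pt]
\item\label{C1}
$\pi_2g=\sigma_*\pi_1$, where $\sigma_*\colon A_1\otimes\Q\to A_2\otimes\Q$ is induced by $\sigma$;
\item\label{C2}
$\beta z=\sigma(z)\beta$ for $z\in\CK_1$, and $\beta\mu_1(x)=\mu_2(gx)\beta$ for $x\in\Omega^d$;
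\item\label{C3}
$\lambda$ induces $g$ on the abelianizations.
\end{enumerate}
We denote by $X(G_1,G_2)\subseteq\GL_d(\Omega)$ the set of matrices $g$ which occur in comparisons.
\end{definition}

\begin{lemma}\label{lem:X}
The set $H=X(G_1,G_1)$ is a closed subgroup, and $X(G_1,G_2)$ is empty or a left coset of $H$.
Both are defined over $\Q$ and have computable vanishing ideals.
Moreover,
\[
\Sigma(G_1,G_2)\subseteq X(G_1,G_2)(\Z).
\]
\end{lemma}
\begin{proof}
For each of the finitely many $\sigma$, the conditions on $(g,\beta,\lambda)$ are explicit polynomial equations over $\Q$.
Comparisons can be composed and inverted.
Hence those from $G_1$ to itself form a linear algebraic group over $\Q$, and its image $H$ is closed.
Likewise, $X(G_1,G_2)$ is empty or a left coset of $H$.
The ideals are obtained by eliminating $\beta$ and $\lambda$ and taking radicals.
All three invariants are functorial for isomorphisms of groups, which gives the last assertion.
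\end{proof}

Comparisons take no account of the integral structure of $M$, and they retain only the eigenvalues of its torsion submodule.
The next proposition shows that, for automorphisms, this loses only a finite index.

\begin{proposition}\label{prop:index}
The subgroup $\Sigma(G,G)$ has finite index in $X(G,G)(\Z)$.
\end{proposition}
\begin{proof}
Let $\Gamma$ be an arithmetic subgroup of the group of comparisons from $G$ to itself; its elements are defined over $\Q$.
We repeatedly replace $\Gamma$ by a subgroup of finite index, until all its matrices $g$ lie in $\Sigma(G,G)$.
By Theorem~\ref{thm:Borel}, this will prove the assertion.

To begin with, we may assume that $\sigma=\id$ and $g\in\GL_d(\Z)$ throughout $\Gamma$.
Then $\alpha=\id\times g$ defines an action of $\Gamma$ on $Q=Q_{\mathrm{tors}}\times\Z^d$.
An additive endomorphism $b$ of a $Q$-module is called \emph{$\alpha$-semilinear} if $b(qm)=\alpha(q)b(m)$.
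Let $T$ be the $\Z$-torsion submodule of $M$, and put $\overline M=M/T\subseteq V$.
Since $M$ is noetherian, $T$ has finite exponent.

\smallskip
\noindent\emph{Step 1: the torsion submodule.}
Let $Q_0$ be the kernel of $Q\to A$.
An element of $Q_0$ is congruent to $1$ modulo every minimal prime of $M$ with infinite quotient.
Some power of it is also congruent to $1$ modulo the remaining minimal primes, and so acts unipotently on $M$.
A further power acts trivially on $T$.
Hence there is a subgroup $Q_*\subseteq Q_0\cap\Z^d$, of finite index in $Q_0$, which acts trivially on $T$.

Since $\ker\pi=Q_0\otimes\Q$, the group $Q_*$ has finite index $k$ in $\ker\pi\cap\Z^d$.
We may assume that $g\equiv1$ modulo $k$ throughout $\Gamma$.
By \ref{C1},
\[
(g-1)\Z^d\subseteq\ker\pi\cap k\Z^d=k(\ker\pi\cap\Z^d)\subseteq Q_*.
\]
Thus $q$ and $\alpha(q)$ have the same image in $A$ and the same action on $T$.
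In particular, $\id_T$ is $\alpha$-semilinear.

\smallskip
\noindent\emph{Step 2: the torsion-free quotient.}
The map $\beta$ commutes with $\CK$ and hence preserves $V^\sharp$, while $\lambda$ preserves $[L,L]=V^u$.
We put
\[
b=\lambda|_{V^u}\oplus\beta|_{V^\sharp}\in\GL(V).
\]
This map is $\alpha$-semilinear.
On $V^u$, this follows from \ref{C3}, because the action of $Q$ is conjugation in \eqref{eq:malcev}.
On $V^\sharp$, it follows from \ref{C2}, \eqref{eq:jordan} and Step~1.

Choose a finitely generated subgroup $M_0\subseteq\overline M$ which spans $V$ over $\Q$ and generates $\overline M$ over $\Z Q$.
It is a lattice in $V$.
Since $b$ is a rational representation of the group of comparisons with $\sigma=\id$, we may assume that $b(M_0)=M_0$ throughout $\Gamma$.
Semilinearity then gives $b(\overline M)=\overline M$.

\smallskip
\noindent\emph{Step 3: the module $M$.}
The ring $\Z Q/\ann\overline M$ has no $\Z$-torsion and has dimension at most one.
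Its quotient by the exponent of $T$ is therefore finite.
The group $\Ext^1_{\Z Q}(\overline M,T)$ is a finitely generated module over this quotient, and so it is finite.

The triples $(\alpha,b,\id_T)$ define an action of $\Gamma$ on this finite set.
We may assume that $\Gamma$ fixes the class of
\[
0\longrightarrow T\longrightarrow M\longrightarrow\overline M\longrightarrow0.
\]
This means that each $b$ lifts to an $\alpha$-semilinear automorphism $\tilde b$ of $M$.
The pairs consisting of an element of $\Gamma$ and such a lift form a group $\widetilde\Gamma$, which maps onto $\Gamma$.

\smallskip
\noindent\emph{Step 4: the extension class.}
The group $\widetilde\Gamma$ acts on $H^2(Q,M)$ through the pairs $(\alpha,\tilde b)$.
We claim that it fixes the image of $e$ in $H^2(Q,V)$.

The module $H^2(Q,V^\sharp)$ is killed by $I$ and by the annihilator of $V^\sharp$.
These generate the unit ideal of $\Q Q$, so $H^2(Q,V^\sharp)=0$.
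The image of $e$ in $H^2(Q,V^u)$ is the class of the pullback of \eqref{eq:malcev} along $Q\to\Q^d$.
By \ref{C3}, the automorphism of $\exp L$ induced by $\lambda$ is compatible with $\alpha$.
Together they give an automorphism of this pullback which induces $b$ on $V^u$ and $\alpha$ on $Q$.
This proves the claim.

By Lemma~\ref{lem:H2}(1), the kernel of $H^2(Q,M)\to H^2(Q,V)$ is finite.
Hence $e$ has a finite orbit under $\widetilde\Gamma$, and the image of its stabilizer has finite index in $\Gamma$.
For every element of this image, Lemma~\ref{lem:H2}(2) shows that $\alpha$ lifts to an automorphism of $G$.
Thus $g\in\Sigma(G,G)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dimone}]
Compute $X=X(G_1,G_2)$ and $H=X(G_1,G_1)$ by Lemma~\ref{lem:X}.
If $X$ is empty, or if Lemma~\ref{lem:coset} shows that $X(\Z)$ is empty, then the groups are not isomorphic.
Otherwise we find $g_0\in X(\Z)$, so that $X(\Z)=g_0H(\Z)$.

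Compute generators of $H(\Z)$ by Theorem~\ref{thm:GS}(2).
Since membership in $\Sigma(G_1,G_1)$ is decidable, we can compute representatives $h_1,\dots,h_s$ for its left cosets in $H(\Z)$.
Indeed, we start with the identity and multiply on the left by the generators and their inverses, keeping each element which represents a new coset.
This process stops by Proposition~\ref{prop:index}.

The set $\Sigma(G_1,G_2)$ is contained in $g_0H(\Z)$ and is stable under right multiplication by $\Sigma(G_1,G_1)$.
It is therefore nonempty if and only if it contains one of $g_0h_1,\dots,g_0h_s$.
This is decided by Corollary~\ref{cor:lift}.
\end{proof}

\subsection{Abelian-by-cyclic groups}

To treat the remaining groups, we extend the module algorithm to certain rings of dimension two.

\begin{theorem}\label{thm:surface}
Let $\Lambda$ be one of $\Z[t]$, $\Z[t^{\pm1}]$, $\F_q[x,y]$ and $\F_q[x^{\pm1},y^{\pm1}]$.
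Then isomorphism of finitely generated $\Lambda$-modules is decidable.
\end{theorem}
\begin{proof}
The ring $\Lambda$ is a regular domain of dimension two, and its unit group has an evident finite generating set.
Its finitely generated projective modules are free \cite{Ses58,Swa78}.

Let $N_1,N_2$ be the given modules.
We compute the torsion submodule $T_i=\ker(N_i\to N_i^{**})$, which has dimension at most one, and put $F_i=N_i/T_i$.
The reflexive module $F_i^{**}$ is projective, hence free, and we find a basis by enumeration.
We may assume that the two ranks agree, and regard $F_1$ and $F_2$ as submodules of $\Lambda^r=F_1^{**}=F_2^{**}$.

A torsion-free module is free at every prime of height at most one.
Hence $\Lambda^r/F_i$ and $\Ext^1_\Lambda(F_1,T_2)$ are supported at maximal ideals, and so they are finite.
Let $\xi_i\in\Ext^1_\Lambda(F_i,T_i)$ be the class of $N_i$.
Then $N_1\cong N_2$ if and only if, for one of the finitely many $\eta\in\Ext^1_\Lambda(F_1,T_2)$, both of the following hold:
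\begin{enumerate}
\item there is an isomorphism $a\colon T_1\to T_2$ with $a_*\xi_1=\eta$;
\item there is an isomorphism $b\colon F_1\to F_2$ with $b^*\xi_2=\eta$.
\end{enumerate}
The equation in (1) defines the empty set or a coset of finite index in $\Hom_\Lambda(T_1,T_2)$.
Thus (1) is decidable by Corollary~\ref{cor:modules}.

For (2), we may assume $r\geq1$.
Taking double duals identifies the isomorphisms $F_1\to F_2$ with the matrices $b\in\GL_r(\Lambda)$ such that $bF_1=F_2$.
The submodule
\[
P=\{b\in\Mat_r(\Lambda)\mid bF_1\subseteq F_2,\ b^*\xi_2=0\}
\]
has finite index in $\Mat_r(\Lambda)$.
Compute an ideal $\fc$ of finite index with $\fc\Lambda^r\subseteq F_1\cap F_2$ and $\fc\Mat_r(\Lambda)\subseteq P$.
Whether a matrix $b\in\GL_r(\Lambda)$ satisfies (2) depends only on its class modulo $\fc$.

The special linear group of a finite commutative ring is generated by elementary matrices.
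Hence the image of $\GL_r(\Lambda)$ in $\GL_r(\Lambda/\fc)$ is generated by the elementary matrices and the images of $\mathrm{diag}(u,1,\dots,1)$ for $u\in\Lambda^\times$.
We list this finite group, with a lift of each element, and test the lifts.
\end{proof}

\begin{theorem}\label{thm:abc}
The isomorphism problem is decidable for finitely generated abelian-by-cyclic groups.
\end{theorem}
\begin{proof}
The dimension of a group is computable and is invariant under isomorphism.
By Theorem~\ref{thm:dimone}, we need only compare groups of dimension greater than one.

Let $G$ be such a group, and let $N$ be an abelian normal subgroup with cyclic quotient.
The quotient is infinite, since otherwise $G$ would have finite Pr\"ufer rank.
Thus $G=N\rtimes\langle t\rangle$, where $N$ is a finitely generated module over $\Lambda=\Z[t^{\pm1}]$ and $M=(t-1)N$.
The group $Q$ acts on $M$ through $\langle t\rangle$.
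As $\dim M>1$, no nonzero element of $\Lambda$ annihilates $M$.
In particular, no nontrivial power of $t$ centralizes $M$.
Therefore $N$ is the centralizer of $[G,G]$, and it is preserved by isomorphisms.

We now compute $N$.
Enumerate the epimorphisms $\tau\colon Q\to\Z$ until one is found whose kernel acts trivially on $M$.
Its kernel is contained in $N/M$, and both subgroups have infinite cyclic quotient.
So $\ker\tau=N/M$.
Let $\widetilde G$ be the group defined by the given presentation in the variety of all groups, and let $\widetilde N\subseteq\widetilde G$ be the preimage of $N$.
The kernel of $\widetilde G\to G$ is the second derived subgroup, which lies in $[\widetilde N,\widetilde N]$.
Hence $N=\widetilde N/[\widetilde N,\widetilde N]$, and the Reidemeister--Schreier method gives a finite presentation of this $\Lambda$-module.

Two such groups $N_1\rtimes\Z$ and $N_2\rtimes\Z$ are isomorphic if and only if $N_1$ is isomorphic to $N_2$ or to its twist by $t\mapsto t^{-1}$.
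Both possibilities are decidable by Theorem~\ref{thm:surface}.
\end{proof}

Theorem~\ref{thm:A} follows by first comparing dimensions and then applying Theorem~\ref{thm:dimone} or Theorem~\ref{thm:abc}.
Its last assertion follows from Example~\ref{ex:rank}.

\begin{remark}
When the groups are isomorphic, an isomorphism can also be found.
One enumerates pairs of homomorphisms in opposite directions and uses the word problem to test whether they are mutually inverse.
Several of our algorithms are exhaustive searches, and we claim no bound on their running time.
\end{remark}

The module algorithm also has a consequence for matrices.

\begin{corollary}\label{cor:matrices}
Let $C$ be a finitely generated commutative ring of dimension at most one.
One can decide whether two tuples in $\Mat_n(C)$ are simultaneously conjugate under $\GL_n(C)$.
\end{corollary}
\begin{proof}
For tuples $(Y_j)$ and $(Y'_j)$ of the same length, let $E\subseteq\Mat_{2n}(C)$ be the centralizer of the matrices $\mathrm{diag}(Y_j,Y'_j)$.
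It contains the two block projections $\eps_1,\eps_2$.
The conjugating matrices are the $E$-invertible elements of $\eps_2E\eps_1$, so Theorem~\ref{thm:algebra} applies.
\end{proof}

Theorem~\ref{thm:surface} does not give the same conclusion over $\Z[t]$, since the centralizer may then be an arbitrary order over a ring of dimension two.
We close with this first case beyond our method.

\begin{question}
Is simultaneous conjugacy of tuples of matrices decidable over $\Z[t]$, or over $\F_q[x,y]$?
\end{question}

\end{document}
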